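\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.1cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\bbA}{\mathbb A}\newcommand{\bbB}{\mathbb B}\newcommand{\bbH}{\mathbb H}
\newcommand{\bP}{\mathbf P}\newcommand{\bE}{\mathbf E}
\newcommand{\cM}{\mathcal M}\newcommand{\cG}{\mathcal G}\newcommand{\cZ}{\mathcal Z}
\newcommand{\cA}{\mathcal A}\newcommand{\cH}{\mathcal H}
\newcommand{\ve}{\varepsilon}\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dist}{dist}

\title[Homogenization of a random microstructure carried by the flow]{Homogenization of a growing cell wall whose random microstructure is carried by the flow}
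\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a Stokes system whose viscosity depends on the position of microfibrils and on the density of non-diffusing cross-links. At the initial time this microstructure is random on a small scale $\ve$. It is then transported by the velocity, and modified by the stress, that it generates itself, both fields being averaged over the length $\ve$ only. On a time interval independent of $\ve$ we prove a large-scale Lipschitz estimate with the same stochastic integrability as in the static theory. We deduce that the solutions converge to the unique solution of a macroscopic problem with memory, and that the macroscopic flow is deterministic. In two dimensions there is no restriction on the volume fraction or on the finite viscosity contrast. The proof combines a weak--strong stability estimate with concentration of measure.
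\end{abstract}

\maketitle

{\small\noindent{\it Key words:} Stochastic homogenization; evolving microstructure; two-phase Stokes flow; large-scale regularity; concentration of measure; plant modelling.

\noindent{\it AMS subject classifications:} 35B27, 35R60, 35Q92, 76M50, 76T20}

\section*{Introduction}

A plant cell grows because its wall creeps under load. The wall is a composite of stiff cellulose microfibrils and a hydrated matrix, whose resistance is regulated by calcium--pectin cross-links. Neither component is static. Cross-links break under stress, and the microfibrils, irregularly placed from the outset, are displaced by the deformation that they control. A macroscopic growth law must therefore be derived from a microstructure that is random and is itself one of the unknowns.

Ptashnyk and Seguin \cite{PS} homogenized a mechano-chemical model of the wall for a periodic array of microfibrils at rest. For non-diffusing cross-links they let the reaction depend on the stress averaged over a ball of fixed radius, and they point out that their compactness argument needs this radius to be independent of the period. The chemistry then responds to the macroscopic stress only. Later work treats viscoelastic walls \cite{PS2}, randomly distributed cells \cite{PP}, growing periodic tissues \cite{BKP}, and locally periodic walls with a local dependence on the deformation \cite{P}. Microstructures that evolve in a prescribed way, or through the radii of periodically placed inclusions, are considered in \cite{Pe,WP}. None of these results concerns a random geometry rearranged by its own microscopic flow.

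The same obstacle is familiar in the theory of suspensions. The effective viscosity of a given random configuration is well understood \cite{DG}. When the particles move, effective dynamics has been derived in dilute regimes \cite{HS}, and semi-dilute corrections are studied in \cite{Du}. Compressible mixtures have been homogenized in one space dimension \cite{BH}. We know of no earlier homogenization theorem, in dimension two or higher, for a non-dilute random mixture that is transported by the flow it generates.

This paper gives such a theorem. We describe the growing wall as an incompressible viscous medium, as in \cite{DJ}. Each material point moves with the velocity, and reacts to the stress, averaged over a ball whose radius is comparable to the spacing $\ve$ of the microfibrils. This averaging retains the fluctuations of the strain rate, which are of order one. We obtain two results on a time interval independent of $\ve$. First, the strain rate is bounded on all scales above $r\ve$, except with probability $Ce^{-cr^d}$. Second, the solutions converge to the unique solution of a two-scale problem, which determines a deterministic macroscopic flow.

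The difficulty is a circularity. Bounds on the strain rate in a random medium \cite{AS,GNO} require the coefficients to be mixing. At positive times our coefficients depend on the whole initial configuration, through a kernel with the non-integrable decay $|x|^{-d}$. The rate at which this dependence grows is governed by the strain rate, which is unbounded. We break the circle in two steps. We compare the solution for a typical configuration with the solution for an arbitrary nearby configuration, using bounds on the first one only. We then use Talagrand's inequality \cite{Ta}, by which all configurations outside a set of exponentially small probability are near a typical one.

Several tools are borrowed. Flows are compared outside a small set of particles by means of maximal functions, following Haj\l asz \cite{Ha} and Crippa and De Lellis \cite{CDL}. Unbounded strain rates are handled by the logarithmic argument of Yudovich \cite{Yu}. Lemma~\ref{lem:morrey} uses the compactness method of Avellaneda and Lin \cite{AL}. The passage to the limit is a form of stochastic two-scale convergence and unfolding \cite{BMW,NV}.

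Section~\ref{sec:model} contains the model and Section~\ref{sec:results} the main results. The a priori estimates are proved in Section~\ref{sec:apriori} and the macroscopic equations are derived in Section~\ref{sec:limit}. Section~\ref{sec:deriv} relates the model to the cell wall, and Section~\ref{sec:summary} lists what remains open.

\section{Formulation of the mathematical model}\label{sec:model}

Let $d\ge2$, $\T=\R^d/\Z^d$, $Y=[0,1)^d$ and $\ve=1/L$ with $L\in\mathbb N$. For $d=2$ the torus represents a section perpendicular to the microfibrils. The unknowns are the velocity $u^\ve$ and the pressure $p^\ve$, both with mean zero, and a state variable $z^\ve$ which records the phase and the cross-link density. They satisfy
\begin{gather}
\dv\sigma^\ve=0,\qquad \dv u^\ve=0,\qquad \sigma^\ve=\bbA(z^\ve)\nabla u^\ve-p^\ve I+f(z^\ve),\label{stokes}\\
\partial_tz^\ve+(\eta_\ve*u^\ve)\cdot\nabla z^\ve=R(z^\ve,q^\ve),\qquad q^\ve=(q_1^\ve,q_2^\ve)=\eta_\ve*(\nabla u^\ve,\sigma^\ve),\label{transport}\\
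z^\ve(0,x)=Z(x,\omega^L,x/\ve),\label{initial}
\end{gather}
where $\eta_\ve=\ve^{-d}\eta(\cdot/\ve)$. Here $\omega=(\omega_k)_{k\in\Z^d}$ is a family of independent, identically distributed variables with values in a finite set. We denote their probability space by $(\Omega,\bP)$, the expectation by $\bE$ and the shifts by $\tau_k$. The configuration $\omega^L$ is the $L$-periodic extension of the restriction of $\omega$ to $[-L/2,L/2)^d$.

\begin{assumption}\label{ass}
\begin{itemize}
\item[1.] The set of states $\cZ\subset\R^n$ is compact. The functions $\bbA$ and $f$ are Lipschitz on $\cZ$, and $\bbA(z)\xi\cdot\xi\ge\lambda|\xi|^2$ for all $\xi\in\R^{d\times d}$ and some $\lambda>0$.
\item[2.] $|R(z,q)|\le C(1+|q|)$ and $|R(z,q)-R(z',q')|\le C(1+|q|)|z-z'|+C|q-q'|$. For every continuous $q(t)$ the equation $\dot z=R(z,q)$ leaves $\cZ$ invariant.
\item[3.] $\eta\in C_c^\infty(B_1)$ is non-negative and has integral one.
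\item[4.] $Z:\T\times\Omega\times\R^d\to\cZ$ is Borel and uniformly Lipschitz in its first argument, and $Z(X,\omega,y+k)=Z(X,\tau_k\omega,y)$ for $k\in\Z^d$. For some fixed $\ell_0$, the value $Z(X,\omega,y)$ depends only on those $\omega_k$ with $|k-y|\le\ell_0$.
\item[5.] Either $d=2$, or $d\ge3$ and $|\bbA(z)-\mu_0\,{\rm Id}|\le c_d\mu_0$ for some $\mu_0>0$, where $c_d$ is a small dimensional constant.
\end{itemize}
\end{assumption}

\noindent{\bf Remark 1.} No regularity of $Z$ in $y$ is required, so the phases may be separated by sharp interfaces. The last condition is used only to ensure that the Meyers exponent exceeds $d$.

\begin{definition}
A solution of \eqref{stokes}--\eqref{initial} is a triple $(z^\ve,u^\ve,p^\ve)$ such that $z^\ve$ takes values in $\cZ$, the system \eqref{stokes} holds weakly at each time with $(u^\ve,p^\ve)\in H^1\times L^2$, the fields $\eta_\ve*u^\ve$ and $q^\ve$ are continuous, and \eqref{transport} holds along the flow $\Phi^\ve_t$ of $\eta_\ve*u^\ve$.
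\end{definition}

The flow $\Phi^\ve_t$ preserves volume.

\section{Formulation of main results}\label{sec:results}

\begin{theorem}\label{th:apriori}
Under Assumption~\ref{ass} the problem \eqref{stokes}--\eqref{initial} has a unique solution for all $t\ge0$. There are $T_*>0$ and $M$, independent of $\ve$, such that for all $t\le T_*$, $X\in\T$ and $r\ge1$,
\[
\bP\Big(\sup_{s\ge r\ve}\fint_{B_s(\Phi_t^\ve(X))}\big(|\nabla u^\ve(t)|^2+|p^\ve(t)|^2\big)dx>M\Big)\le Me^{-r^d/M}.
\]
\end{theorem}

The limit problem is written in material coordinates. A field $g(X,\omega,y)$ is \emph{stationary} if $g(X,\omega,y+k)=g(X,\tau_k\omega,y)$ for $k\in\Z^d$. We set $\langle g\rangle(X)=\bE\int_Yg\,dy$ and identify the square integrable stationary fields with $\bbH=L^2(\T\times\Omega\times Y)$. A \emph{test field} is a stationary field which is smooth in $(X,y)$ and, for $y\in Y$, depends on finitely many $\omega_k$. Let $\cG$ be the closure in $\bbH$ of the matrix fields $\nabla_X\bar w(X)+\nabla_yw_1$, with $\bar w$ smooth and $w_1$ a test field. By the Weyl decomposition \cite[Chapter~7]{JKO}, $\cG$ consists of the fields $H$ that are curl-free in $y$ and whose mean $\langle H\rangle$ is the gradient of a periodic function of $X$.

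The unknowns are stationary fields $F$, $z$, $\Gamma$, $p$ depending also on $t$. We require that $F=\nabla_y\phi$, where $\phi(t,X,\omega,\cdot)$ is a volume-preserving $C^1$ diffeomorphism of $\R^d$, and that
\begin{gather}
\Gamma F\in\cG,\quad \sigma F^{-T}\perp\cG,\quad \sigma=\bbA(z)\Gamma-pI+f(z),\quad \tr\Gamma=0,\quad \textstyle\int_\T\langle p\rangle\,dX=0,\label{macro1}\\
\partial_tF=q_1F,\quad \partial_tz=R(z,q),\quad F|_{t=0}=I,\quad z|_{t=0}=Z,\label{macro2}\\
q(y)=\int_{\R^d}\eta\big(\phi(y)-\phi(\xi)\big)\,(\Gamma,\sigma)(\xi)\,d\xi.\label{macro3}
\end{gather}
We call a solution \emph{regular} if, for some $M$, all $t$ and $r\ge1$, and a.e.\ $X$,
\begin{equation}\label{regular}
\bP\Big(\sup_{y\in Y}\,\sup_{s\ge r}\fint_{\phi^{-1}(B_s(\phi(y)))}\big(|\Gamma|^2+p^2\big)d\xi>M\Big)\le Me^{-r^d/M}.
\end{equation}

\begin{theorem}\label{th:macro}
Under Assumption~\ref{ass} the problem \eqref{macro1}--\eqref{macro3} has exactly one regular solution on $[0,T_*]$. For every $t\le T_*$ and every Lipschitz function $g$,
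\begin{equation}\label{conv}
\int_\T g\big(X,\nabla\Phi_t^\ve(X),(z^\ve,\nabla u^\ve,p^\ve)(t,\Phi^\ve_t(X))\big)dX\longrightarrow\int_\T\big\langle g(X,F,z,\Gamma,p)\big\rangle dX\quad\text{in }L^1(\Omega)
\end{equation}
as $\ve\to0$. In particular, $\Phi^\ve_t$ converges in $L^2(\T)$, in probability, to a deterministic map $\bar\Phi_t$ satisfying
\[
\nabla\bar\Phi_t=\langle F\rangle,\qquad \dv_X\langle\sigma F^{-T}\rangle=0.
\]
\end{theorem}

The fields $\nabla_yw_1$ in \eqref{macro1} give the cell problem, posed in the deformed microstructure, and the fields $\nabla_X\bar w$ give the macroscopic balance of forces. The memory of the material is stored in $F$ and $z$.

\section{\textit{A priori} estimates and existence and uniqueness results for the microscopic model}\label{sec:apriori}

We rescale so that the microstructure has size one. The equations then hold on $\T_L=\R^d/L\Z^d$ with $\eta$ in place of $\eta_\ve$, and we extend all fields periodically to $\R^d$. We drop the superscripts and write $U=(\nabla u,p)$, $v=\eta*u$ and $F=\nabla\Phi_t$. We consider the family of initial states
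\[
z_0(y)=Z(h+y/L,\omega^L,y),\qquad h\in\T,
\]
so that \eqref{initial} corresponds to $h=0$.

We write $x$ for positions and $y$ for material labels, and use the same letter for a field and for its composition with the flow. A field belonging to a second, primed solution is composed with its own flow $\Phi'_t$ when it is evaluated at a label. As functions of the label, $F$, $z$, $U$ and $q$ are equivariant:
\begin{equation}\label{equiv}
g(h,\omega^L,y+k)=g(h+k/L,\tau_k\omega^L,y),\qquad k\in\Z^d.
\end{equation}
Constants $C$ and $c$ depend only on the data in Assumption~\ref{ass}.

\subsection{Estimates for the Stokes system}
Put $\|g\|_{s,x}=(\fint_{B_s(x)}|g|^2)^{1/2}$ and $\cM g(x)=\sup_{s\ge1}\fint_{B_s(x)}|g|$. Then
\begin{equation}\label{max}
\cM g(\tilde x)\le(1+|x-\tilde x|)^d\cM g(x),\qquad \|\cM g\|_{s,x}\le C\sup_{s'\ge s}\|g\|_{s',x},
\end{equation}
the second bound being a consequence of the maximal theorem. If $\zeta$ is Lipschitz and $|\nabla\zeta(x)|\le\fint_{B_2(x)}|g|$ for a.e.\ $x$, then the pointwise inequality of \cite{Ha} gives
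\begin{equation}\label{haj}
|\zeta(x)-\zeta(\tilde x)|\le C\big(\cM g(x)+\cM g(\tilde x)\big)|x-\tilde x|.
\end{equation}

For a measurable $\bbB$ with values in $\bbA(\cZ)$ consider the system
\begin{equation}\label{lin}
\dv(\bbB\nabla w-\pi I+g)=0,\qquad \dv w=g_0,\qquad \textstyle\int_{\T_L}\pi=\int_{\T_L}g_1,
\end{equation}
and put $\mathsf g=|g|+|g_0|+|g_1|$. The Meyers estimates for the Stokes system \cite{GM} state that there is $m>2$ such that
\begin{equation}\label{meyers}
\|(\nabla w,\pi)\|_{L^j(\T_L)}\le C\|\mathsf g\|_{L^j(\T_L)},\qquad j=2,m,
\end{equation}
and such that solutions of the first two equations in $B_{2s}(x)$, with $g_0=0$, satisfy
\begin{equation}\label{rh}
\Big(\fint_{B_s(x)}|\nabla w|^m+\big|\pi-\textstyle\fint_{B_s(x)}\pi\big|^m\Big)^{1/m}\le C\big(\|\nabla w\|_{2s,x}+\|g\|_{L^\infty}\big).
\end{equation}
Any prescribed $m$ is allowed when $\bbB$ is close enough to a multiple of the identity, by perturbation of the Calder\'on--Zygmund estimates. By Assumption~\ref{ass}.5 we may therefore fix $m>d$. We set $\beta=1-2/m$.

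Let $\rho(x)=\min\{1,(2-|x|)^+\}$. For $r\ge1$ define
\[
V_r(x)=\sup_{s\ge r}s^{-d/2}\big\|\rho\big((\cdot-x)/s\big)(1+|U|)\big\|_{L^2(\R^d)},\qquad V=V_1.
\]
Thus $V_r(x)$ is comparable to $\sup_{s\ge r}\|1+|U|\|_{s,x}$, and
\begin{equation}\label{V0}
V_r\le C(r'/r)^{d/2}V_{r'}\ \ (r\le r'),\qquad V_r(\tilde x)\le C(1+|x-\tilde x|/r)^{d/2}V_r(x).
\end{equation}
From \eqref{meyers}, \eqref{rh} and the maximal theorem we get
\begin{equation}\label{V1}
\fint_{\T_L}V^m\le C,\qquad V_L\le C,\qquad \Big(\fint_{B_s(x)}(1+|U|)^m\Big)^{1/m}+\fint_{B_s(x)}V\le CV_r(x)\quad(s\ge r).
\end{equation}
Since $m>d$, Morrey's inequality gives
\begin{equation}\label{V2}
|v(x)-v(\tilde x)|\le C\min\big\{V(x)|x-\tilde x|,\ V_r(x)(r+|x-\tilde x|)\big\},\qquad |q|+|\nabla q|\le CV.
\end{equation}
By Gronwall's inequality,
\begin{equation}\label{flow}
\Big|\log\frac{r+|\Phi_t(y)-\Phi_t(\tilde y)|}{r+|y-\tilde y|}\Big|\le C\int_0^tV_r(t',y)\,dt',\qquad |F|+|F^{-1}|\le Ce^{C\int_0^tV}.
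\end{equation}
Hence, if $\int_0^tV_r(t',y)dt'\le C$, the flow maps balls of radius $s\ge r$ about $y$ to sets comparable to balls about $\Phi_t(y)$.

Put $a=\beta/16$. For $r\le L$ we call a positive function $\mu$ on $[r,\infty)$ a \emph{majorant} if $s^a\mu(s)$ is non-increasing on $[r,L]$ and $\mu$ is constant on $[L,\infty)$. For periodic $g$ it suffices to check a bound $\|g\|_{s,x}\le C\mu(s)$ on $[r,L]$.

\begin{lemma}\label{lem:morrey}
There are $\vt_*>0$ and events $\cH_r=\cH_r(L)$, with $\inf_L\bP(\cH_r)\to1$ as $r\to\infty$, that have the following property. Let $\omega\in\cH_r$, $r\le L$ and $y_0\in Y$, and let $\mu$ be a majorant. If \eqref{lin} holds and
\[
\fint_{B_s(y_0)}|\bbB-\bbA(z_0)|\le\vt_*,\qquad \|\mathsf g\|_{s,y_0}\le\mu(s)\qquad\text{for all }s\ge r,
\]
then $\|(\nabla w,\pi)\|_{s,y_0}\le C\mu(s)$ for all $s\ge r$.
\end{lemma}

\begin{proof}
For fixed $h$ the field $\bbA_h(y)=\bbA(Z(h,\omega,y))$ is stationary and ergodic, so the Stokes system with this coefficient homogenizes almost surely. That is, if $s_n\to\infty$, weak $H^1$ limits of solutions of the homogeneous system with coefficient $\bbA_h(s_n\,\cdot)$ solve a Stokes system with constant coefficients, whose ellipticity constants depend only on those of $\bbA$. The classical proof \cite[Chapter~7]{JKO} applies: the Lax--Milgram theorem gives correctors among trace-free stationary gradients, the Weyl decomposition gives their pressures, and the ergodic theorem and the div--curl lemma identify the limit.

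Solutions of the constant-coefficient system are Lipschitz in the interior. Arguing by contradiction, and using Rellich's theorem and Caccioppoli's inequality, we find $C_0$ with the following property. For each $\theta<1/8$, almost surely for all large $s$ and all $y_0\in Y$, every solution of the homogeneous system with coefficient $\bbA_h$ in $B_{s/2}(y_0)$ satisfies
\begin{equation}\label{decay}
\|\nabla w\|_{\theta s,y_0}\le C_0\|\nabla w\|_{s/2,y_0}.
\end{equation}
Let $\cH_r$ be the event that \eqref{decay} holds for $r\le s\le\vt_*L$ and for all $h$ in a finite $\vt_*$-net of $\T$. The constants $\theta$ and $\vt_*$ are chosen below.

For such $s$, the mean of $|\bbB-\bbA_{h'}|$ over $B_s(y_0)$ is at most $C\vt_*$ for some $h'$ in the net. By the energy estimate, $\nabla w$ is within $C\mu(s)$, in the norm $\|\cdot\|_{s,y_0}$, of the gradient of a solution of the homogeneous system with coefficient $\bbB$. Compare the latter in $B_{s/2}(y_0)$ with the solution for $\bbA_{h'}$ having the same boundary values, and use \eqref{rh}. This gives
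\[
\|\nabla w\|_{\theta s,y_0}\le C\big(1+\theta^{-d/2}\vt_*^{\beta/2}\big)\|\nabla w\|_{s,y_0}+C\theta^{-d/2}\mu(s).
\]
Choose $\theta$, and then $\vt_*$, so that the first factor is at most $\theta^{-a}/2$. For $s\ge\vt_*L$ the assertion follows from \eqref{meyers}. Since $\mu(\theta s)\ge\theta^{-a}\mu(s)$, iteration gives the bound for $\nabla w$ at all $s\ge r$.

The equation then yields $\|\pi-\fint_{B_s(y_0)}\pi\|_{s,y_0}\le C\mu(s)$. Summing over dyadic radii between $s$ and $L$, and using \eqref{meyers} at the radius $L$, bounds the mean of $\pi$ as well.
\end{proof}

\subsection{Comparison of two solutions}

\begin{lemma}\label{lem:change}
Let $(z,u,p)$ and $(z',u',p')$ satisfy the Stokes system. Let $\Psi$ be bi-Lipschitz, with $\Psi-{\rm id}$ periodic, and suppose that $\Psi$ preserves volume or that $|\nabla\Psi-I|\le1/2$. Put
\[
W=U'\circ\Psi-U,\qquad e_\Psi=|\nabla\Psi-I|+|(\nabla\Psi)^{-1}-I|.
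\]
Then $w=u'\circ\Psi-u$ and $\pi=p'\circ\Psi-p$ solve \eqref{lin} with $\bbB=\bbA(z'\circ\Psi)$, and
\[
\mathsf g+|W-(\nabla w,\pi)|\le C|z'\circ\Psi-z|(1+|U|)+Ce_\Psi(1+|U|+|W|).
\]
\end{lemma}

\begin{proof}
The field $(\sigma'\circ\Psi)\,{\rm cof}\,\nabla\Psi$ is divergence-free, $\nabla(u'\circ\Psi)=(\nabla u'\circ\Psi)\nabla\Psi$, and $(p'\circ\Psi)\det\nabla\Psi$ has mean zero. Subtract the equations for $(u,p)$.
\end{proof}

This lemma gives well-posedness for fixed $L$. Given a divergence-free $v$ and a field $q$, bounded in $C^2$ and $C^1$ respectively, solve \eqref{transport} along the flow of $v$. Then solve \eqref{stokes} and compute new fields $v$ and $q$. By Lemma~\ref{lem:change} with $\Psi=\Phi'_t\circ\Phi_t^{-1}$ and by \eqref{meyers}, this map is a contraction in $C([0,\tau];C^1\times C^0)$ for small $\tau$. The step $\tau$ depends only on $L$, because $\|U\|_{L^2(\T_L)}\le C_L$. Thus the solution is global and unique. As a function of the label, $U$ is continuous in $(t,h)$ with values in $L^2$. Hence $V_r$, $q$ and $\nabla v$ are uniformly continuous.

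The map $\Phi'_t\circ\Phi^{-1}_t$ is of no use for estimates uniform in $L$, since its gradient may be large. We keep it only on part of the labels. Fix a small $\vt>0$, depending only on the constants in \eqref{meyers} and Lemma~\ref{lem:morrey}. For two solutions put $b=\Phi'_t-\Phi_t$, and write $x=\Phi_t(y)$ and $\tilde x=\Phi_t(\tilde y)$. We call a continuous periodic function $D$ of the label, with values in $(0,1]$, \emph{admissible at time $t$} if
\begin{align}
&D(\tilde y)\le2(1+|x-\tilde x|)^dD(y)&&\text{for all }y,\tilde y,\label{A1}\\
&|b(y)-b(\tilde y)|\le\vt\big(D(y)+D(\tilde y)\big)|x-\tilde x|,\quad |z'(y)-z(y)|\le D(y)&&\text{if }D(y),D(\tilde y)<1.\label{A2}
\end{align}
As a function of $x$, the displacement $b$ is $2\vt$-Lipschitz on $\{D<1\}$. McShane's formula extends it to a periodic Lipschitz function $\Psi-{\rm id}$. (We take $\Psi={\rm id}$ if the set is empty.) Then
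\begin{equation}\label{Psi}
\Psi\circ\Phi_t=\Phi'_t\ \text{ on }\{D<1\},\qquad e_\Psi\le C\vt D,\qquad |z'\circ\Psi-z|\le CD.
\end{equation}
With $W$ as in Lemma~\ref{lem:change} we put $N=|W|+DV$.

\begin{lemma}\label{lem:step}
If $D$ is admissible at time $t$, then
\begin{equation}\label{dq}
|q'(\Psi(x))-q(x)|\le C\fint_{B_2(x)}N.
\end{equation}
Moreover, $\min\{1,D+C_1\tau\cM N\}$ is admissible at time $t+\tau$. Here $C_1$ is independent of $L$, and $\tau$ is any sufficiently small step, the required smallness depending on $L$ and on a lower bound for $D$.
\end{lemma}

\begin{proof}
We have
\[
q'(\Psi(x))=\int\eta\big(\Psi(x)-\Psi(\xi)\big)\det\nabla\Psi(\xi)\,(\nabla u',\sigma')(\Psi(\xi))\,d\xi.
\]
The kernel is supported in $B_2(x)$. By \eqref{A1} and \eqref{Psi} it differs from $\eta(x-\xi)$ by at most $CD(x)$. Also $|\sigma'\circ\Psi-\sigma|\le C|W|+CD(1+|U|)$. This proves \eqref{dq}.

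The function $\zeta=v'\circ\Psi-v$ has gradient $(q_1'\circ\Psi-q_1)\nabla\Psi+q_1(\nabla\Psi-I)$, which is bounded by $C\fint_{B_2(x)}N$. Put $n(y)=\cM N(x)$ and note that $n\ge cDV$. On $\{D<1\}$ we have $\partial_tb=\zeta$. Therefore \eqref{haj}, \eqref{V2} and Assumption~\ref{ass}.2 give, at time $t$ and for labels in this set,
\[
\big|\partial_t\big(b(y)-b(\tilde y)\big)\big|\le C\big(n(y)+n(\tilde y)\big)|x-\tilde x|,\qquad |\partial_t(z'-z)(y)|\le Cn(y).
\]
For all labels, \eqref{V2} gives $|\partial_t(x-\tilde x)|\le C\min\{V(x),V(\tilde x)\}|x-\tilde x|$, and
\[
\big(D(y)+D(\tilde y)\big)\min\{V(x),V(\tilde x)\}\le C\big(n(y)+n(\tilde y)\big).
\]
So if $C_1$ is large compared with $C/\vt$, increasing $D$ at the rate $C_1n$ preserves \eqref{A2} to first order in $\tau$, with a margin.

Next let $\varrho=(1+|x-\tilde x|)^d$. By \eqref{max}, the left side of \eqref{A1} grows at a rate of at most $C_1\varrho\,n(y)$. The right side grows at a rate of at least $2C_1\varrho\,n(y)-C\varrho\,D(y)V(x)$, which is again larger by a margin.

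The margins are proportional to $n\ge c\min D$. For fixed $L$ the errors of higher order are $o(\tau)|x-\tilde x|$, $o(\tau)$ and $o(\tau)\varrho$ respectively, by uniform continuity. They are therefore absorbed for small $\tau$. Truncation at $1$ preserves both conditions.
\end{proof}

Starting from an admissible $D_0$, we obtain a non-decreasing sequence $D(t_j)$ on a grid $t_j=j\tau$ which ends at a given time $T$. We take $\tau$ so small that the functions $V$, $V_r$ and $V'_r$ change by at most $1$ during a step. Riemann sums of these functions, and of $e^{V/A}$ with $A\ge1$, are then comparable to the corresponding integrals.

\subsection{Stability estimates}
Let $A(T)$ be the smallest $A\ge1$ such that
\begin{equation}\label{boot}
\bE\int_Ye^{V(t,y)/A}dy\le2\qquad\text{for all }h\in\T\text{ and }t\le T.
\end{equation}
For fixed $L$ it is finite and continuous in $T$. In this subsection $A=A(T)$, and we assume that
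\begin{equation}\label{small}
AT\le c_0,
\end{equation}
with a small constant $c_0$. The constants $C$ and $c$ do not depend on $A$ or $T$. We write $\|g\|_j=(\bE\fint_{\T_L}|g|^j)^{1/j}$. Since the flows preserve volume, this norm may be computed in positions or in labels.

\begin{lemma}\label{lem:shift}
There is $\gamma\in(d/m,1)$ such that, for $t\le T$, the solutions with the same $\omega$ and with parameters $h$ and $h'$ satisfy, as functions of the label,
\begin{equation}\label{shift}
\|V'-V\|_m+\|q'-q\|_m\le CA|h'-h|^\gamma,\qquad \|U'-U\|_2\le CA|h'-h|^{\beta\gamma}.
\end{equation}
The functions $h\mapsto V(t)$ and $h\mapsto q(t)$, with values in $L^m(\Omega\times Y)$, are H\"older continuous with exponent $\gamma-d/m$ and constant $CA$. For every $\nu>0$,
\begin{equation}\label{A2bound}
A_1:=\sup_{h,\,t\le T}\bE\int_YV(t,y)\,dy\le C_\nu+\nu A.
\end{equation}
\end{lemma}

\begin{proof}
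We may assume that $t=T$ and that $\delta=C|h'-h|$ is small. The constant $D_0=\delta$ is admissible. Lemma~\ref{lem:change}, \eqref{meyers} and the smallness of $\vt$ give $\|W\|_m\le C\|D(1+|U|)\|_m$. By \eqref{A1} and \eqref{V1} this is at most $C\|DV\|_m$.

If $0\le G\le1$ and $\|G\|_m\le\kappa\le1/e$, then splitting $V$ at the level $mA\log(1/\kappa)$ and using \eqref{boot} shows that
\begin{equation}\label{osgood}
\|GV\|_m\le CA\kappa\log(1/\kappa).
\end{equation}
Fix $d/m<\gamma<\gamma'<1$ and put $\kappa(t)=\delta^{1-(1-\gamma')t/T}$. If $\|D(t_j)\|_m\le\kappa(t_j)$, then
\[
\|D(t_{j+1})\|_m\le\kappa(t_j)+CA\tau\kappa(t_j)\log(1/\delta)\le\kappa(t_{j+1})
\]
by \eqref{small}. Thus $\|D(T)\|_m\le\delta^{\gamma'}$ and $\|N(T)\|_m\le CA\delta^\gamma$.

On $\{D<1\}$ the difference $q'-q$ is bounded by \eqref{dq}. To estimate $V'-V$ on this set, change variables by $\Psi$ in the definition of $V'$. By \eqref{haj}, the cut-off function changes at the point $\xi$ by at most $C(\cM D(x)+\cM D(\xi))$. The triangle inequality then gives
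\[
|V'(\Psi(x))-V(x)|\le CV(x)\cM D(x)+C\Big(\cM\big[\big(|W|+(1+|U|)\cM D\big)^2\big](x)\Big)^{1/2}.
\]
As $m>2$, the maximal theorem and \eqref{osgood} with $G=\cM D$ bound the norm of the right side by $CA\delta^\gamma$. On $\{D=1\}$ both differences are at most $CD(V+V')$, and \eqref{osgood} applies again. For $U'-U$ we use $W$ on $\{D<1\}$ and H\"older's inequality on $\{D=1\}$. This proves \eqref{shift}.

Integrate the $m$th power of \eqref{shift} over $h$, with $h'-h$ fixed, and use \eqref{equiv}. We find that $h\mapsto V(t)\in L^m(\Omega\times Y)$ has modulus of continuity $CA|h'-h|^\gamma$ in $L^m(\T)$. Hence its averages over concentric cubes of sides $\ell$ and $\ell/2$ differ by at most $CA\ell^{\gamma-d/m}$. Summation over dyadic $\ell$ gives the H\"older bound, and the same argument applies to $q$. By \eqref{V1}, the average over a cube of side $\ell$ is at most $C\ell^{-d/m}$. Taking $\ell$ small proves \eqref{A2bound}.
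\end{proof}

We now fix $h$ and vary the configuration. For periodic configurations, and for a reference label $y_0\in Y$, define
\begin{gather*}
\dist_r(\omega,\omega')=\sum_{k\in[-L/2,L/2)^d,\ \omega_k\ne\omega'_k}\alpha_k,\qquad \alpha_k=(1+|k|/r)^{-d+1/2},\\
\Theta(t)=\sup_{r\le s\le L}\frac rs\fint_{B_s(y_0)}e^{V(t,y)/A}dy.
\end{gather*}
Then $\sum\alpha_k^2\le Cr^d$. Summing over dyadic radii and using \eqref{boot} gives $\bE\,\Theta(t)\le C$.

In the next lemma nothing is assumed about the second solution.

\begin{lemma}\label{lem:local}
There are $\vt_1,\delta_0>0$ with the following property. Let $d\le r\le L$ and $0<\delta\le\delta_0$, and suppose that
\begin{equation}\label{good}
\omega\in\cH_r,\qquad \int_0^TV_r(t,y_0)\,dt\le\vt_1,\qquad \delta^2\fint_0^T\Theta(t)\,dt\le1.
\end{equation}
Then every $\omega'$ with $\dist_r(\omega,\omega')\le c\delta^2r^d$ satisfies
\begin{equation}\label{loc1}
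\sup_{y\in Y}V'_r(T,y)\le CV_r(T,y_0).
\end{equation}
If $\delta$ is also small in terms of $r$, then
\begin{equation}\label{loc2}
\sup_{y\in Y}|q'(T,y)-q(T,y)|\le C_r\delta^{\beta/2}V_r(T,y_0).
\end{equation}
\end{lemma}

\begin{proof}
Write $x_0=\Phi_t(y_0)$, and let $[g]_s$ be the quadratic mean of $g$ over the ball of labels $B_s(y_0)$. By \eqref{flow} and \eqref{good}, for $s\ge r$ a bound by a majorant for $[g]_s$ is equivalent, up to a constant, to the same bound for $\|g\|_{s,x_0}$. Put $\kappa(s)=\delta\,(r/\min\{s,L\})^{1/4}$.

\emph{Step 1: the initial discrepancy.} We may assume that the periodic set $J=\{k:\omega_k\ne\omega'_k\}$ is not empty. By Assumption~\ref{ass}.4, the function $D_0(y)=\min\{1,C(1+\dist(y,J))^{-d}\}$ is admissible at time zero. For $r\le s\le L$, summing over one period of $J$,
\[
[D_0]_s^2\le Cs^{-d}\sum_k(1+|k|/s)^{-d}\le Cs^{-d}(s/r)^{d-1/2}\dist_r(\omega,\omega')\le\kappa(s)^2.
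\]
We shall prove by induction over the grid that
\begin{equation}\label{ind}
[D(t)]_s\le2\kappa(s)^{1-t/2T},\qquad r\le s\le L.
\end{equation}

\emph{Step 2: an elliptic estimate.} Suppose that \eqref{ind} holds at time $t$. We claim that, for every majorant $\mu$,
\begin{equation}\label{ell}
\|D(1+|U|)\|_{s,x_0}\le\mu(s)\ \ (s\ge r)\qquad\Longrightarrow\qquad\|W\|_{s,x_0}\le C\mu(s)\ \ (s\ge r).
\end{equation}
Let $\Sigma$ be the set of labels with $\int_0^TV(t',y)dt'\le\vt$. By \eqref{V1} and \eqref{good}, its complement has density at most $C\vt_1/\vt$ in each ball $B_s(y_0)$ with $s\ge r$. On $\Sigma$, the map $\Phi_t-{\rm id}$ is $C\vt$-Lipschitz by \eqref{V2}, and $|z(t)-z_0|\le C\vt$. Extend $\Phi_t|_\Sigma$ to a map $\Psi_0$ with $\Psi_0-{\rm id}$ periodic and $|\nabla\Psi_0-I|\le C\vt$. Since $\Sigma$ meets $B_r(y_0)$, we have $|\Psi_0(y_0)-x_0|\le Cr$.

The coefficient $\bbB=\bbA(z'\circ\Psi\circ\Psi_0)$ satisfies
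\[
\fint_{B_s(y_0)}|\bbB-\bbA(z_0)|\le C\big(\delta^{1/2}+\vt+\vt_1/\vt\big)\le\vt_*\qquad(s\ge r),
\]
if $\vt$, $\vt_1$ and $\delta_0$ are small. Substitute $x=\Psi_0(y)$ in the system of Lemma~\ref{lem:change}. We obtain \eqref{lin} with this coefficient and with
\[
\mathsf g\le C\big(D(1+|U|)+\vt|W|\big)\circ\Psi_0.
\]
Apply Lemma~\ref{lem:morrey} and absorb the last term in the finite quantity $\sup_{s\ge r}\|W\|_{s,x_0}/\mu(s)$. This proves \eqref{ell}.

\emph{Step 3: the induction.} Put $\ell=\log(1/\kappa(s))$. We have
\[
DV\le8A\ell D+(V-8A\ell)^+,\qquad \big((V-8A\ell)^+\big)^2\le4A^2\kappa^8e^{V/A}.
\]
Since $s/r\le\kappa^{-4}$ and $\kappa\le\delta$, it follows that
\[
[DV]_s\le CA\big(\ell\,\kappa^{1-t/2T}+\delta\,\Theta(t)^{1/2}\kappa\big).
\]
For $\delta\le e^{-4}$ the right side is a majorant. By \eqref{A1}, it also bounds $\|D(1+|U|)\|_{s,x_0}$ up to a constant. By \eqref{ell} and \eqref{max}, it therefore bounds $[\cM N]_s$ up to a constant.

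We sum over the grid, using $\int_0^t\ell\,\kappa^{1-t'/2T}dt'\le2T\kappa^{1-t/2T}$ and the last condition in \eqref{good}. At the next grid time $t$ this gives
\[
[D(t)]_s\le(1+CAT)\,\kappa^{1-t/2T}.
\]
So \eqref{ind} follows from \eqref{small}.

\emph{Step 4: conclusion.} By H\"older's inequality, \eqref{V1} and \eqref{ind},
\[
\|D(1+|U|)\|_{s,x_0}\le C\kappa(s)^{\beta/2}V_r(t,y_0).
\]
The right side is a majorant, so \eqref{ell} gives the same bound for $\|W\|_{s,x_0}$.

Choose $y_*\in B_r(y_0)$ with $D(T,y_*)<1$. Then $\Phi'_t(y_*)=\Psi(\Phi_t(y_*))$ at all grid times, and hence $V'_r(t,y_*)\le CV_r(t,y_0)$. We may now apply \eqref{flow} to the second solution at the label $y_*$. It gives $|\Phi'_T(y)-\Phi'_T(y_*)|\le Cr$ for $y\in Y$, and \eqref{loc1} follows from \eqref{V0}.

Finally, \eqref{A1} and \eqref{ind} give $D(T)\le C_r\delta^{1/2}$ within distance $Cr$ of $x_0$. For small $\delta$ we thus have $D(T)<1$ on $Y$, and \eqref{loc2} follows from \eqref{dq}.
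\end{proof}

\subsection{Proof of Theorem~\ref{th:apriori}}
We use Talagrand's inequality \cite[Section~4.1]{Ta} in the following form. For a product measure, a set $\cA$, and the Hamming distance with weights $\alpha_k$,
\begin{equation}\label{tal}
\bP(\cA)\,\bP\big(\dist(\cdot,\cA)\ge\lambda\big)\le\exp\Big(-\frac{\lambda^2}{4\sum\alpha_k^2}\Big).
\end{equation}

Assume \eqref{small} and fix $h$. By \eqref{boot} and the definition of $A_1$, there is $y_0\in Y$ with
\[
\bE\int_0^TV(t,y_0)\,dt\le CAT,\qquad \bE\,V(T,y_0)\le CA_1.
\]
Let $\cA$ be the set of configurations satisfying \eqref{good} and $V(T,y_0)\le C'A_1$. By Markov's inequality and Lemma~\ref{lem:morrey}, we can fix $c_0$, $\delta$, $C'$ and $r_0$, independently of $A$, $T$ and $L$, so that $\bP(\cA)\ge1/2$ for $r_0\le r\le L$. Inequality \eqref{tal} with $\lambda=c\delta^2r^d$, together with \eqref{loc1}, gives
\begin{equation}\label{tail}
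\bP\Big(\sup_{y\in Y}V_r(T,y)>CA_1\Big)\le Ce^{-cr^d}.
\end{equation}
After enlarging $C$ this holds for all $r\ge1$, since $V_r\le C$ for $r\ge L$. It holds equally at all earlier times.

As $V\le Cr^{d/2}V_r$, the variable $\sup_YV/A_1$ has a Gaussian tail with fixed constants. Hence $A\le CA_1$. Taking $\nu=1/(2C)$ in \eqref{A2bound}, we obtain $A\le A_*$ for a constant $A_*$.

We have shown that $TA(T)\le c_0$ implies $A(T)\le A_*$. By continuity, $A(T)\le A_*$ for all $T\le T_*:=c_0/(2A_*)$. Thus \eqref{tail} holds up to time $T_*$ with $A_1\le C$, uniformly in $h$ and $L$. In view of \eqref{equiv}, this is the assertion. \qed

\medskip
From now on $M$ denotes a bound for $CA_1$ in \eqref{tail}, and we decrease $T_*$ so that $MT_*\le\vt_1/2$. By \eqref{tail} and \eqref{V0},
\begin{equation}\label{moments}
\bE\sup_Y\big(V_r(t)-M\big)^+\le Ce^{-cr^d},\qquad \bE\sup_Ye^{jV(t)}\le C_j\quad\text{for every }j.
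\end{equation}

\section{Convergence results and the derivation of the macroscopic equations}\label{sec:limit}

We restore the index $L$ and regard $F^L$, $z^L$, $U^L=(\Gamma^L,p^L)$ and $q^L$ as functions of $(t,h,\omega,y)$. The parameter $h$ plays the part of the macroscopic variable $X$. By \eqref{equiv}, the norm of such a field in $\bbH$ is the quadratic mean over $h$ of its norm $\|\cdot\|_2$.

\subsection{Convergence results}

\begin{lemma}\label{lem:compact}
The sequence $q^L$ is relatively compact in $C([0,T_*]\times\T;L^2(\Omega\times Y))$.
\end{lemma}

\begin{proof}
By \eqref{V2}, \eqref{flow} and \eqref{moments}, the fields $q^L(t,h)$ are bounded in $L^j(\Omega;W^{1,\infty}(Y))$ for every $j$. They are equicontinuous in $h$ by Lemma~\ref{lem:shift}.

For $t<t'$ apply Lemma~\ref{lem:change} with $\Psi=\Phi_{t'}\circ\Phi_t^{-1}$. The quantity $e_\Psi+|z(t')\circ\Psi-z(t)|$ is at most $C(\exp(C\int_t^{t'}V)-1)$, and this is $O(t'-t)$ in every norm $\|\cdot\|_j$. By \eqref{meyers} and H\"older's inequality, $\|U(t')-U(t)\|_2\le C(t'-t)$. Now
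\begin{equation}\label{qL}
q^L(t,y)=\int\eta\big(\Phi_t(y)-\Phi_t(\xi)\big)(\Gamma^L,\sigma^L)(t,\xi)\,d\xi,
\end{equation}
and by \eqref{V2} the change in the kernel is bounded by the same exponential expression. Hence $\|q^L(t')-q^L(t)\|_2\le C(t'-t)$. Together with the equicontinuity in $h$, this gives equicontinuity in $(t,h)$.

It remains to prove compactness in $\omega$. Fix $\nu\in(0,1/4)$, and let $\cA$ be the set of configurations satisfying \eqref{good} with $T=t$ and $y_0=0$, and satisfying $V_r(t,0)\le M$. By Lemma~\ref{lem:morrey}, \eqref{tail} and \eqref{moments} we can choose $r$, and then $\delta$, so that $\bP(\cA)\ge1-\nu^2$ and the right side of \eqref{loc2} is at most $\nu$ on $\cA$. These choices are uniform in $t$, $h$ and $L\ge r$.

Let $\mathcal F_K$ be generated by the $\omega_k$ with $|k|\le K$. Outside an event of probability $\nu$ we have $\bP(\cA\,|\,\mathcal F_K)\ge3/4$. Let $\varphi$ be a component of $q^L(t,h,\cdot,y)$ and $\bar\varphi$ its conditional median. Outside the same event, both $\cA\cap\{\varphi\le\bar\varphi\}$ and $\cA\cap\{\varphi\ge\bar\varphi\}$ have conditional probability at least $1/4$.

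Apply \eqref{tal} to the conditional measure. Since $\sum_{|k|>K}\alpha_k^2\to0$, for large $K$ a configuration lies within distance $c\delta^2r^d$ of both sets with conditional probability at least $1-\nu$. For such a configuration \eqref{loc2} gives $|\varphi-\bar\varphi|\le\nu$. In view of the moment bounds,
\[
q^L-\bE(q^L|\mathcal F_K)\to0\quad\text{in }L^2(\Omega\times Y)\quad\text{as }K\to\infty,
\]
uniformly in $t$, $h$ and $L$. The space $L^2(\Omega,\mathcal F_K)$ has finite dimension, so the theorems of Rellich and Arzel\`a--Ascoli complete the proof.
\end{proof}

Pass to a subsequence along which $q^L\to q$. The fields $F^L$ and $z^L$ solve $\partial_tF^L=q^L_1F^L$ and $\partial_tz^L=R(z^L,q^L)$. By Gronwall's inequality and \eqref{moments} they converge to the solution $(F,z)$ of \eqref{macro2}. The convergence holds in $L^j(\Omega\times Y)$ for every $j$, uniformly in $(t,h)$, and so does that of $(F^L)^{-1}$.

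By \eqref{equiv}, the fields converge on every cell $Y+k$ to the stationary extensions of their limits. The gradients $\nabla_yF^L$ have bounded moments, so $F^L\to F$ locally uniformly in $y$, in probability. Hence $\Phi_t-\Phi_t(0)$ converges to a volume-preserving $C^1$ diffeomorphism $\phi$ with $\nabla_y\phi=F$.

\subsection{Derivation of the macroscopic equations}
Fix $t$. We first record three facts.

\smallskip
(i) \emph{If $H^L$ is equivariant, is the gradient of a periodic function of $y$, and converges weakly in $\bbH$ to $H$, then $H\in\cG$.} The limit is stationary and curl-free in $y$. Testing with divergence-free fields of the form $\psi(h+y/L)$ shows that $\langle H\rangle$ is a gradient.

\smallskip
(ii) \emph{If $P^L$ is equivariant, periodic and divergence-free in $y$, and converges weakly in $\bbH$ to $P$, then $P\perp\cG$.} It suffices to test with $L\bar w(h+y/L)+w_1(h+y/L,\omega^L,y)$.

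\smallskip
(iii) \emph{Let $\pi^L$ be equivariant, have spatial mean zero, be bounded in $L^m$, and converge weakly to $\pi$.} Put $\Xi^L=\nabla^2\Delta^{-1}\pi^L$, the operator acting in the position variable. Then $\Xi^L$ is bounded in $L^m$, and $\Xi^LF^L$ is a gradient in $y$. By (i), every weak limit $\Xi$ satisfies
\begin{equation}\label{infsup}
\Xi F\in\cG,\qquad \tr\Xi=\pi,\qquad \|\Xi\|_\bbH\le\liminf\|\pi^L\|_\bbH.
\end{equation}
In particular, let $\pi$ be a test field with mean zero, and let $\pi^L$ be $\pi(h+y/L,\omega^L,y)$ minus its spatial mean. This mean tends to zero by the law of large numbers. We obtain a field $\Xi$ as in \eqref{infsup} with $\|\Xi\|_\bbH\le\|\pi\|_\bbH$.

\begin{lemma}\label{lem:energy}
Let $U=(\Gamma,p)$ and $U'=(\Gamma',p')$ belong to $L^m$ and solve \eqref{macro1}, with the above $(F,z)$ and with another pair $(F',z')$ respectively. Suppose that $\det F'=1$ and that $F'$ has finite moments of all orders. Put $G=F'F^{-1}$ and $g=|G-I|+|G^{-1}-I|+|z'-z|$. Then
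\[
\|U'-U\|_\bbH\le C\|g(1+|U'|)\|_\bbH.
\]
\end{lemma}

\begin{proof}
Denote the norm on the right by $e$, and put $\Xi_0=\Gamma'G-\Gamma$. Then $\Xi_0F\in\cG$ and $\|\tr\Xi_0\|_\bbH\le Ce$. The field $\sigma'G^{-T}-\sigma$ is orthogonal to every $\Xi$ with $\Xi F\in\cG$. It equals $\bbA(z)\Xi_0-(p'-p)I$ up to an error of norm $Ce$.

Testing with the fields from (iii) gives $\|p'-p\|_\bbH\le C\|\Xi_0\|_\bbH+Ce$. Testing with $\Xi_0$ gives $\lambda\|\Xi_0\|^2_\bbH\le Ce(\|p'-p\|_\bbH+\|\Xi_0\|_\bbH)$. The assertion follows.
\end{proof}

The sequence $U^L(t)$ is bounded in $L^m$. The field $\Gamma^LF^L$ is a gradient and $\sigma^L(F^L)^{-T}$ is divergence-free. By (i), (ii) and the strong convergence of $(F^L,z^L)$, every weak limit $U$ solves \eqref{macro1}. By Lemma~\ref{lem:energy} it is unique, so no further subsequence is needed.

The convergence is strong. With brackets denoting the scalar product of $\bbH$,
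\[
(\bbA(z^L)\Gamma^L,\Gamma^L)=-(f(z^L),\Gamma^L)\longrightarrow-(f(z),\Gamma)=(\bbA(z)\Gamma,\Gamma),
\]
so $\Gamma^L\to\Gamma$ in $\bbH$. Using (iii) with $\pi^L=p^L$,
\[
\|p^L\|^2_\bbH=(\bbA(z^L)\Gamma^L+f(z^L),\Xi^L)\longrightarrow(\bbA(z)\Gamma+f(z),\Xi)=\|p\|^2_\bbH.
\]
We can now pass to the limit in \eqref{qL}, where by \eqref{flow} the kernel is supported in $|\xi-y|\le C\exp(C\int V)$. This gives \eqref{macro3}. Fatou's lemma and \eqref{tail} give \eqref{regular}. Thus the limit is a regular solution.

\subsection{Uniqueness for the macroscopic problem. Proof of Theorem~\ref{th:macro}}
Let $(F',z',U')$ be any regular solution. For a.e.\ $(X,\omega)$, the field $U'\circ(\phi')^{-1}$ consists of the velocity gradient and the pressure of a solution of \eqref{stokes} in $\R^d$. By \eqref{macro2} and \eqref{macro3}, the increments of $\phi'$ move with the averaged velocity. Hence the local estimates in \eqref{V0}--\eqref{flow} apply to it. By \eqref{regular}, so does \eqref{moments}, after enlarging $M$. In particular $U'\in L^m$, and $F'$ has all moments.

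Let $g$ be as in Lemma~\ref{lem:energy}. For a large number $\Lambda$ put $g_\Lambda(y)=\operatorname{ess\,sup}_{B_\Lambda(y)}g$, the ball being a ball of labels. By covering and stationarity, $\|g_{C\Lambda}\|_\bbH\le C\|g_\Lambda\|_\bbH$.

Call $(t,X,\omega,y)$ \emph{ordinary} if both solutions satisfy
\[
V_\Lambda(t,y)\le M+1,\qquad \int_0^tV_\Lambda(t',y)\,dt'\le MT_*+1.
\]
At each time the remaining points have measure at most $Ce^{-c\Lambda^d}$. By H\"older's inequality and \eqref{moments}, they contribute at most $Ce^{-c\Lambda^d}$ to each of the norms below.

At an ordinary point, \eqref{flow} has three consequences for both solutions. The unit ball about the position of any label in $B_\Lambda(y)$ is the image of a subset of $B_{C\Lambda}(y)$. The mean of $|U|^2$ over $B_{C\Lambda}(y)$ is bounded. Consequently $|q|\le C\Lambda^{d/2}$ on $B_\Lambda(y)$.

Averaging over balls and using stationarity, we obtain from Lemma~\ref{lem:energy}
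\begin{equation}\label{uni1}
\|(\Gamma',\sigma')-(\Gamma,\sigma)\|_\bbH\le C\|g(1+|U|+|U'|)\|_\bbH\le C\|g_\Lambda\|_\bbH+Ce^{-c\Lambda^d}.
\end{equation}

Next compare the kernels in \eqref{macro3} at a label $\tilde y\in B_\Lambda(y)$, where $y$ is ordinary. They both vanish unless $|\phi(\tilde y)-\phi(\xi)|<1$ or $|\phi'(\tilde y)-\phi'(\xi)|<1$, and this set of $\xi$ has bounded measure. In the first case, integrate $G-I$ along the segment joining the two positions. In the second case, do the same with $G^{-1}-I$. In either case the kernels differ by at most $Cg_{C\Lambda}(y)$. Therefore, on $B_\Lambda(y)$,
\begin{equation}\label{uni2}
|q'-q|\le C\|(\Gamma',\sigma')-(\Gamma,\sigma)\|_{L^2(B_{C\Lambda}(y))}+C\Lambda^{d/2}g_{C\Lambda}(y).
\end{equation}

Finally, $\partial_tG=q_1'G-Gq_1$ and $\partial_tG^{-1}=q_1G^{-1}-G^{-1}q'_1$. Together with Assumption~\ref{ass}.2 this gives
\[
\partial_tg\le C(1+|q|+|q'|)g+C|q'-q|.
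\]
Combining this with \eqref{uni1} and \eqref{uni2},
\[
\|g_\Lambda(t)\|_\bbH\le C\Lambda^{d/2}\int_0^t\|g_\Lambda(t')\|_\bbH\,dt'+Ce^{-c\Lambda^d}.
\]
Hence $\|g(t)\|_\bbH\le C\exp(C\Lambda^{d/2}T_*-c\Lambda^d)$. Letting $\Lambda\to\infty$ gives $g=0$, and then $U'=U$. This proves uniqueness, and it follows that the whole sequence converges.

It remains to prove \eqref{conv}. For a Lipschitz function $g$ as in the theorem, put
\[
I^L(h)=\fint_{\T_L}g(h+y/L,F^L,z^L,U^L)\,dy,
\]
and let $I$ be the right side of \eqref{conv}. The field $g(h+y/L,F^L,z^L,U^L)$ converges strongly in $\bbH$ to $g(h,F,z,U)$. Approximate the limit by a test field, and use \eqref{equiv} and the law of large numbers. This gives $\int_\T\bE|I^L(h)-I|\,dh\to0$. By Lemma~\ref{lem:shift} and the equations for $F^L$ and $z^L$, the functions $h\mapsto I^L(h)\in L^1(\Omega)$ are equicontinuous. Thus $\bE|I^L(0)-I|\to0$, which is \eqref{conv}.

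By truncation and the moment bounds, we may take $g$ to be an entry of $F$ times a smooth function of $X$. So $\nabla\Phi^\ve_t$ converges weakly to $\langle F\rangle$, in probability. Since $\Phi^\ve_t-{\rm id}$ has mean zero, the convergence of $\Phi^\ve_t$ follows from Rellich's theorem. The macroscopic balance of forces is contained in \eqref{macro1}. \qed

\section{Derivation of the mathematical model}\label{sec:deriv}

Let $\chi\in\{0,1\}$ indicate the microfibrils and let $b\in[0,b_{\max}]$ be the density of calcium--pectin cross-links. On the time scale of growth we neglect inertia and elasticity. We take the stress to be
\[
2\mu(\chi,b)\,\mathrm{sym}\nabla u-pI+f,\qquad \mu\ge\mu_0>0,
\]
where $f$ is an active stress carried by the material. Since $\dv(\nabla u^T)=0$, we may subtract $\mu_0\nabla u^T$ without changing the balance of forces or the trace of the stress. This gives \eqref{stokes} with
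\[
\bbA\xi=2\mu\,\mathrm{sym}\,\xi-\mu_0\xi^T,\qquad \bbA\xi\cdot\xi\ge\mu_0|\xi|^2.
\]
Anisotropic viscosities are treated in the same way. Including the initial position among the components of $z$, with zero reaction rate, allows $f$ and the kinetic coefficients to vary on the macroscopic scale.

The phase is conserved along trajectories. For the cross-links we use the breakage law of \cite{PS}, together with a saturating rate of formation:
\[
R_\chi=0,\qquad R_b=k_{\rm on}(b_{\max}-b)-k_b\,b\,(\tr q_2)^+.
\]
The interval $[0,b_{\max}]$ is invariant, and Assumption~\ref{ass}.2 holds. The kernel $\eta_\ve$ represents the finite length of the wall polymers, and its support may be any fixed fraction of the spacing between microfibrils. In the transport equation it acts as a Leray regularization on the scale of the microstructure.

An admissible initial state is obtained by placing in each lattice cell, independently, one of finitely many arrangements of microfibril sections. Taking $R=0$ gives the motion of a random mixture of two viscous fluids.

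\section{Summary}\label{sec:summary}

We have derived a macroscopic law for a random viscous composite whose microstructure is moved and modified by its own flow and stress. The evolved microstructure remains a stationary function of the initial randomness, the strain rate keeps its large-scale regularity, and the macroscopic motion is deterministic.

The result has four limitations. The time $T_*$ is independent of $\ve$ but finite, and we do not know whether the estimates can break down later. In three dimensions we need a restriction on the viscosity contrast. The averaging on the scale $\ve$ and the boundedness of the viscosity are both used, so rigid particles are not covered. Finally, the diffusing chemical species of \cite{PS} are replaced here by given kinetic coefficients.

\begin{thebibliography}{99}\small
\bibitem{AS} S. Armstrong, C. Smart, Quantitative stochastic homogenization of convex integral functionals, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).
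\bibitem{AL} M. Avellaneda, F.-H. Lin, Compactness methods in the theory of homogenization, Comm. Pure Appl. Math. 40 (1987).
\bibitem{BKP} A. Boudaoud, A. Kiss, M. Ptashnyk, Multiscale modelling and analysis of growth of plant tissues, arXiv:2302.08449.
\bibitem{BMW} A. Bourgeat, A. Mikeli\'c, S. Wright, Stochastic two-scale convergence in the mean and applications, J. Reine Angew. Math. 456 (1994).
\bibitem{BH} D. Bresch, M. Hillairet, A compressible multifluid system with new physical relaxation terms, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).
\bibitem{CDL} G. Crippa, C. De Lellis, Estimates and regularity results for the DiPerna--Lions flow, J. Reine Angew. Math. 616 (2008).
\bibitem{Du} M. Duerinckx, Semi-dilute rheology of particle suspensions: derivation of Doi-type models, Arch. Ration. Mech. Anal. 248 (2024).
\bibitem{DG} M. Duerinckx, A. Gloria, Corrector equations in fluid mechanics: effective viscosity of colloidal suspensions, Arch. Ration. Mech. Anal. 239 (2021).
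\bibitem{DJ} R. Dyson, O. Jensen, A fibre-reinforced fluid model of anisotropic plant cell growth, J. Fluid Mech. 655 (2010).
\bibitem{GM} M. Giaquinta, G. Modica, Non linear systems of the type of the stationary Navier--Stokes system, J. Reine Angew. Math. 330 (1982).
\bibitem{GNO} A. Gloria, S. Neukamm, F. Otto, A regularity theory for random elliptic operators, Milan J. Math. 88 (2020).
\bibitem{Ha} P. Haj\l asz, Sobolev spaces on an arbitrary metric space, Potential Anal. 5 (1996).
\bibitem{HS} R. H\"ofer, R. Schubert, The influence of Einstein's effective viscosity on sedimentation at very small particle volume fraction, Ann. Inst. H. Poincar\'e C 38 (2021).
\bibitem{JKO} V. Jikov, S. Kozlov, O. Oleinik, Homogenization of Differential Operators and Integral Functionals, Springer, 1994.
\bibitem{NV} S. Neukamm, M. Varga, Stochastic unfolding and homogenization of spring network models, Multiscale Model. Simul. 16 (2018).
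\bibitem{Pe} M. Peter, Homogenisation in domains with evolving microstructure, C. R. M\'ecanique 335 (2007).
\bibitem{PP} A. Piatnitski, M. Ptashnyk, Homogenization of biomechanical models of plant tissues with randomly distributed cells, arXiv:1909.04712.
\bibitem{P} M. Ptashnyk, Locally periodic homogenization of multiscale models for plant tissue biomechanics, arXiv:2606.20939.
\bibitem{PS} M. Ptashnyk, B. Seguin, Homogenization of a system of elastic and reaction-diffusion equations modelling plant cell wall biomechanics, arXiv:1410.6911.
\bibitem{PS2} M. Ptashnyk, B. Seguin, Homogenization of a viscoelastic model for plant cell wall biomechanics, arXiv:1512.09268.
\bibitem{Ta} M. Talagrand, Concentration of measure and isoperimetric inequalities in product spaces, Publ. Math. IH\'ES 81 (1995).
\bibitem{WP} D. Wiedemann, M. Peter, Homogenisation of local colloid evolution induced by reaction and diffusion, Nonlinear Anal. 227 (2023).
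\bibitem{Yu} V. Yudovich, Non-stationary flows of an ideal incompressible fluid, Zh. Vychisl. Mat. Mat. Fiz. 3 (1963).
\end{thebibliography}

\end{document}
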